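# The top Lê number of the square of a function in topologically trivial families

Claude

*Autonomous unpublished manuscript*

## Introduction

Massey's Lê numbers $\lambda^i(f)$ [Ma1] extend the Milnor number to functions with non-isolated critical points. Fernández de Bobadilla and Gaffney [BG] computed them for the square of a square-free function $f$, and gave two applications. One is a formula for the Euler obstruction of $V(f)$ in terms of the fixed Lê cycles. The other is that the Lê numbers, including the top one, can jump in a topologically right trivial family.

They asked for which functions the top Lê number is a topological invariant ([BG, Question 1.7]). For squares they found no jump. The top Lê number of $f^2$ is the multiplicity of $f$, so this case is Zariski's multiplicity conjecture.

Two recent preprints [O1], [O2], which we do not use, give counterexamples to that conjecture for pairs of germs, one of them in $\mathbf C^4$. For families of isolated singularities the conjecture is a theorem of Fernández de Bobadilla and Pełka [BP], who record the non-isolated case as open. Massey [Ma3] deduced the case of aligned singularities from their theorem. Some line singularities had been treated earlier; see [ER].

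In this paper we prove the following (Theorem 3.2). *A topologically trivial family of hypersurface germs is equimultiple if its singular set has dimension at most two. The same holds for singular sets of any dimension if the trivialization respects Whitney stratifications of the fibers.*

In particular, Zariski's conjecture holds for all topologically trivial families in $\mathbf C^3$ and $\mathbf C^4$, with no hypothesis on the singularities. In these dimensions we also determine exactly which Lê numbers are constant in right trivial families. We do not settle the case of a singular set of dimension at least three together with a trivialization that respects no Whitney stratification.

The Euler obstruction formula of [BG] reflects the fact that the fixed Lê cycles control the characteristic cycle of $V(f)$. Our main tool is that they also control the multiplicity. We construct a complex of sheaves that detects the multiplicity and whose microsupport lies in the conormal varieties of these cycles and the zero section. The proof does not use [BP], and it gives a short new proof of their theorem for holomorphic families.

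The construction is suggested by McLean's description of the multiplicity through Floer cohomology [Mc], and by the contact loci of [BBLN]. The use of finitely many Fourier modes goes back to Conley and Zehnder [CZ], and the use of sheaves in place of Floer theory to Tamarkin [Ta]. The other ingredient is the normality of the center of minimal exponent, proved by Schnell and Yang [SY] as an extension of a theorem of Kawamata.

In the first section we construct the complex. In the second we study the topological strata of a singular set of dimension at most two, and obtain along the way a conjecture of Fernández de Bobadilla on one-dimensional critical sets. In the third we prove the main theorem. The fourth contains examples.

## 1. A complex of sheaves that detects the multiplicity

Setup: Let $f$ be a non-constant holomorphic function on a connected open set $U\subset\mathbf C^n$, with critical set $S(f)\subset V(f)$. Let $\Lambda(f)\subset T^*U$ consist of the pairs $(x,\xi)$ such that $x\in S(f)$ and either $\xi=0$ or $[\xi]$ is a limit of directions $[df(x_j)]$ with $x_j\to x$. Thus $\mathbf P\Lambda(f)$ is the exceptional divisor of the blowup of the Jacobian ideal. Its components are the conormal varieties of the fixed Lê cycles.

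We identify a complex covector with its real part. A complex $\mathcal F$ of sheaves of $\mathbf C$-vector spaces is *$f$-admissible* if its microsupport $SS(\mathcal F)$ lies in the union of $\Lambda(f)$ and the zero section.

Complexes may be unbounded and may have infinite-dimensional stalks. The results we quote from [KS] hold in this generality ([RS], [GPS, §4]). Whitney stratifications are complex analytic with connected strata, and a stratification of a hypersurface is completed by its complement. *Constructible* means that the cohomology sheaves are locally constant on the strata. We write $\phi$ for vanishing cycles, and we use three known facts.

**(A)** A complex is constructible for a Whitney stratification if and only if its microsupport lies in the union of the conormal bundles of the strata ([GPS, Proposition 4.8]).

**(B)** If $\mathcal F$ is constructible and $t$ is holomorphic with $t(p)=0$, then $(\phi_t\mathcal F)_p$ is the cone of the natural map
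$$\mathcal F_p\to R\Gamma(B_\rho(p)\cap\{t=c\},\mathcal F),\qquad 0<|c|\ll\rho\ll1.$$
It vanishes if $dt(p)\notin SS(\mathcal F)$ ([KS, §8.6]).

**(C)** If $P$ is perverse and $g$ is holomorphic, the projectivized characteristic cycle of $\bigoplus_c\phi_{g-c}P$ is, up to sign, the exceptional divisor of the blowup of the characteristic cycle of $P$ along the graph of $dg$ ([Ma2, Theorem 2.10]). Since all multiplicities have the same sign, this has two consequences. First, $SS(\phi_f\mathbf C)=\Lambda(f)$. Second, if $t$ is a submersion and $\phi_{t-c}P=0$ for all $c$, then the graph of $dt$ misses $SS(P)$.

The nearby cycles of $f$ are the restriction to $V(f)$ of the derived direct image of a local system on $U\setminus V(f)$. So, wherever the pair $(U,V(f))$ is homeomorphic to a product with $\mathbf R^k$, the complex $\phi_f\mathbf C$ is pulled back from the other factor. In particular it is constructible for every Whitney stratification of $V(f)$. By (A) and (C), *so is every $f$-admissible complex.*

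**Theorem (1.1)** *Let $m\ge1$ and let $B$ be a small ball about a point of $U$. There exist an $f$-admissible complex $\mathcal F$ on $B$, a vector space $\mathbf k$, and a morphism $\varepsilon:\mathcal F\to\mathbf k_B$ with the following property. The map $\varepsilon_x:H^0(\mathcal F)_x\to\mathbf k$ is zero if $\operatorname{mult}_xf>m$, and is non-zero if $\operatorname{mult}_xf=m$.*

In preparation for the proof we introduce some spaces of loops. Let $K$ be a large integer and put $L=(\log K)^{m+2}$. Constants $C$ do not depend on $K$. On a ball slightly larger than $B$, the Łojasiewicz inequality gives
$$|f|\le C|df|^{1+a}\quad\text{for some }0<a\le1.$$

Let $E=E_+\oplus E_-$ be the space of loops
$$\gamma(\theta)=\sum_{0<|k|\le K^2}\gamma_ke^{ik\theta},\qquad \gamma_k\in\mathbf C^n,$$
split according to the sign of $k$. Put
$$Q_\pm(\gamma)=L\sum_{\pm k>0}|k|\,|\gamma_k|^2,\qquad D=\{Q_+\le1,\ Q_-<1\}.$$
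Write $\|\cdot\|$ for the $L^2$ norm with respect to $d\theta/2\pi$. For $\gamma\in\overline D$ we have $\|\gamma'\|\le CK$. By Cauchy–Schwarz we also have
$$\sup|\gamma|\le\delta:=C(\log K/L)^{1/2}=C(\log K)^{-(m+1)/2}.$$
So, for $K$ large, the function
$$W(x,\gamma)=\frac1{2\pi}\int_0^{2\pi}e^{-im\theta}f(x+\gamma(\theta))\,d\theta$$
is defined near $B\times\overline D$. Put
$$\mathcal Z=\{(x,\gamma)\in B\times D:\operatorname{Re}W\ge1/K\}.$$

**Lemma (1.2)** *Suppose that at a point $(x,\gamma)\in B\times\overline D$ we have*
$$\lambda K\,d\operatorname{Re}W-\nu_+dQ_++\nu_-dQ_-=\operatorname{Re}(\xi\cdot dx),$$
*where $\lambda,\nu_+,\nu_-\ge0$ are not all zero, $\lambda=0$ unless $\operatorname{Re}W=1/K$, and $\nu_\pm=0$ unless $Q_\pm=1$. Then $\xi\ne0$ if $K$ is large. Every limit as $K\to\infty$ of such points $(x,[\xi])$ lies in $\mathbf P\Lambda(f)$.*

**Proof.** Let $R$ be the vector field on $E$ whose value at $\gamma$ is $-i\gamma'$; its $k$-th coefficient is $k\gamma_k$. Integration by parts gives $RW=mW$. Also $RQ_\pm=\pm A_\pm$, where
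$$A_\pm=2L\sum_{\pm k>0}k^2|\gamma_k|^2\ge2Q_\pm .$$
Evaluating the equation on $R$ gives
$$\lambda m=\nu_+A_++\nu_-A_-.$$
Hence $\lambda\neq0$, and we may take $\lambda=1$. Then $\nu_\pm\le m/2$.

Put
$$v(\theta)=Ke^{-im\theta}df(x+\gamma(\theta))=\sum_kv_ke^{ik\theta}.$$
Then $K\,dW=v_0\cdot dx+\sum v_{-k}\cdot d\gamma_k$. So the equation says that $v_0=\xi$, and that $v_{-k}=\pm2\nu_\pm L|k|\,\overline{\gamma_k}$ for $0<\pm k\le K^2$. Therefore
$$\sum_{0<|k|\le K^2}|v_k|^2=2L(\nu_+^2A_++\nu_-^2A_-)\le m^2L.$$
Since $\|v'\|\le CK(1+\|\gamma'\|)\le CK^2$, the remaining coefficients satisfy $\sum_{|k|>K^2}|v_k|^2\le C$. Thus
$$\|v-\xi\|\le C\sqrt L.$$

On the other hand, the Łojasiewicz inequality gives
$$1=K\operatorname{Re}W\le CK^{-a}\|v\|^{1+a}.$$
So $\|v\|$ grows at least like a positive power of $K$, and $\|v-\xi\|=o(|\xi|)$. In particular $\xi\neq0$, and for some $\theta$ the direction of $df(x+\gamma(\theta))$ is within $o(1)$ of $[\xi]$.

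It remains to see that $df(x)\to0$. We have $v=Ke^{-im\theta}df(x)+O(K\delta)$. Taking the mean and using $m\ge1$ gives $|\xi|\le CK\delta$. Hence
$$K|df(x)|\le\|v\|+CK\delta\le CK\delta,$$
and $\delta\to0$. ∎

**Proof of Theorem 1.1.** The sheaf $\mathbf C_{\mathcal Z}$ is the tensor product of the constant sheaves on $\{\operatorname{Re}W\ge1/K\}$, $\{Q_+\le1\}$ and $\{Q_-<1\}$. The first set has smooth boundary because $RW=mW$.

By [KS, 5.3.3], the microsupports of the three factors consist of the three terms on the left side of the equation in Lemma 1.2, with the same conditions on the multipliers. By the lemma, no non-trivial sum of such terms vanishes. So $SS(\mathbf C_{\mathcal Z})$ consists of such sums ([KS, 5.4.14]).

The projection $\pi$ to $B$ is proper on $\overline{\mathcal Z}$. By [KS, 5.4.4], every non-zero covector in $SS(R\pi_!\mathbf C_{\mathcal Z})$ is therefore one of the $(x,\xi)$ of the lemma.

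Let $r=\dim_{\mathbf R}E_-$. Since $D$ is the product of a closed ball and an open $r$-ball, $R\pi_!\mathbf C_{B\times D}[r]=\mathbf C_B$. Dualizing the restriction to the closed subset $\mathcal Z$ gives a morphism
$$\varepsilon_K:\mathcal F_K:=R\mathcal Hom(R\pi_!\mathbf C_{\mathcal Z}[r],\mathbf C_B)\to\mathbf C_B .$$
Dualizing only changes the sign of the microsupport. By Verdier duality, for a ball $B_1\subset B$ the map $H^0(B_1,\mathcal F_K)\to\mathbf C$ is the transpose of
$$\mathrm{res}:\mathbf C=H_c^{2n+r}(B_1\times D)\to H_c^{2n+r}\bigl(\mathcal Z\cap(B_1\times D)\bigr).$$

Suppose that $x\in B_1$ and $\operatorname{mult}_xf>m$. A loop $\gamma\in E_+\cap D$ bounds a holomorphic disc centered at $0$. On this disc $f(x+\gamma)$ vanishes at the center to order greater than $m$, so $W(x,\gamma)=0$. Thus $\mathcal Z$ misses the compact set $\{x\}\times(E_+\cap D)$. The generator of $H_c^{2n+r}(B_1\times D)$ can be supported in any neighborhood of this set. Hence $\mathrm{res}=0$.

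Suppose now that $\operatorname{mult}_xf=m$. Let $P_y$ be the degree $m$ term of the Taylor series of $f$ at $y$. Choose a unit vector $u$ and a ball $B_1$ about $x$ on which $\operatorname{Re}P_y(u)\ge c_0>0$. Consider the loops
$$\gamma=L^{-1/2}ue^{i\theta}+\gamma_-,\qquad\gamma_-\in E_-\cap D.$$
In the expansion of $f(y+\gamma)$, the terms of degree less than $m$ contain no frequency $m$. Hence
$$W(y,\gamma)=L^{-m/2}P_y(u)+O(\delta^{m+1}).$$
Since $(m+1)^2>m(m+2)$, we have $\delta^{m+1}=o(L^{-m/2})$. So $\operatorname{Re}W\ge1/K$ for $K$ large. Thus $\mathcal Z$ contains $B_1\times\{L^{-1/2}ue^{i\theta}\}\times(E_-\cap D)$. The generator restricts to a generator on this set, so $\mathrm{res}\ne0$.

Finally, let $\mathcal F$ be the cone of $\bigoplus_K\mathcal F_K\to\prod_K\mathcal F_K$, with $K$ running over all large integers. Let $\mathbf k=\prod\mathbf C/\bigoplus\mathbf C$, and let $\varepsilon$ be induced by the $\varepsilon_K$.

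The microsupport of a sum or a product lies in the closure of the union of the microsupports ([KS, Exercise V.7], [GV]). Omitting finitely many $K$ does not change $\mathcal F$. So $\mathcal F$ is $f$-admissible by Lemma 1.2.

The map from the sum to the product is injective on the cohomology of stalks. Hence $H^0(\mathcal F)_x$ is a quotient of $\varinjlim_{B_1\ni x}\prod_KH^0(B_1,\mathcal F_K)$. The two computations of $\mathrm{res}$ now give the assertions about $\varepsilon_x$. ∎

## 2. The topological strata of a singular set of dimension at most two

Setup: Let $g$ be square-free on $U$, with $X=V(g)$ and $\Sigma=S(g)\subset X$. Let $P$ be the perverse sheaf $\phi_g\mathbf C[n-1]$. By A'Campo's theorem [A], $P$ has support $\Sigma$, and a homeomorphism between embedded reduced hypersurfaces preserves their singular sets.

**Lemma (2.1)** *For each $p\in\Sigma$, some composition factor of the germ of $P$ at $p$ has support that is normal at $p$.*

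**Proof.** Take $U$ small about $p$. In [SY] the center of minimal exponent $Y\ni p$ is defined so that $\mathcal O_Y$ is the lowest Hodge piece of a certain pure Hodge module. This module is a weight-graded piece of an eigenspace of the vanishing cycles. It is proved there that $Y$ is reduced and normal.

Decompose the Hodge module by strict support. As $\mathcal O_{Y,p}$ is indecomposable, only one summand contributes to it. The lowest Hodge piece of that summand is torsion-free on its support [Sa], so the support is $Y$. ∎

The conjecture of Fernández de Bobadilla studied in [HM] follows at once.

**Corollary (2.2)** *Suppose that $\Sigma$ is an irreducible curve at $p$, and that the Milnor fiber at $p$ has the same cohomology as the Milnor fibers at nearby points of $\Sigma$. Then $\Sigma$ is smooth at $p$.*

**Proof.** The reduced cohomology is concentrated in degree $n-2$. In this degree the map from $p$ to a nearby point is injective by perversity, hence bijective. So $P$ is a shifted local system on the topological disc $\Sigma$, and all its composition factors have support $\Sigma$. By Lemma 2.1 the curve $\Sigma$ is normal. ∎

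Assume now that $\dim\Sigma\le2$. Call two points *alike* if the germs of $(U,X)$ at them are homeomorphic. Put $\Sigma_2=\Sigma$. For $k=2$ and then $k=1$, let $T_k$ be the set of points that have a neighborhood in $\Sigma_k$ of pure dimension $k$ in which all points are alike. Put $\Sigma_{k-1}=\Sigma_k\setminus T_k$. Homeomorphisms of pairs preserve all these sets.

Fix any Whitney stratification of $X$. By the Thom–Mather theorem, each $\Sigma_k$ is a closed union of strata of dimension at most $k$, hence analytic. Each point of $T_k$ is alike to a point of a $k$-dimensional stratum in $\Sigma_k$. So $T_k$ is a topological manifold along which $(U,X)$ is locally the product of $\mathbf C^k$ with a cone. In particular, the cohomology sheaves of $P$ are locally constant on $T_k$.

**Lemma (2.3)** *Suppose $\dim\Sigma\le2$. Then $T_2$ and $T_1$ are smooth. The cohomology sheaves of any $g$-admissible complex $\mathcal F$ are locally constant on $U\setminus\Sigma$, on $T_2$ and on $T_1$.*

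**Proof.** The assertion on $U\setminus\Sigma$ is clear.

Let $p\in T_2$. Near $p$, the complex $P$ is a shifted local system on the topological manifold $\Sigma$, so its composition factors have support $\Sigma$. By Lemma 2.1, $\Sigma$ is normal at $p$. By Mumford's theorem [Mu], a normal surface which is a topological manifold is smooth. Hence $\Lambda(g)=SS(P)$ is the conormal bundle of $\Sigma$ near $p$, and (A) applies.

Now let $p\in T_1$, and write $T$ for the germ of $T_1$ at $p$. By the product structure, $\Sigma$ is the union of $T$ and finitely many sheets $Z_i$, possibly none. Each pair $(Z_i,T)$ is homeomorphic to $(\mathbf C^2,\mathbf C)$. Since $\Sigma\setminus T$ is smooth, the $Z_i$ are the two-dimensional irreducible components of $\Sigma$.

Each normalization $\widetilde Z_i\to Z_i$ is a homeomorphism, so $\widetilde Z_i$ is smooth by Mumford's theorem. The preimage $\widetilde T_i\subset\widetilde Z_i$ of $T$ is an unknotted plane curve germ, so it is smooth too.

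The complex $P$ is constructible for the strata $T$ and $Z_i\setminus T$, along which $\Sigma$ is a topological product. Its composition factors are therefore intersection complexes of local systems on these strata ([BBD, §2.1]). In particular, none is supported at $p$. By Lemma 2.1, either $T$ or some $Z_i$ is normal. In the second case $Z_i=\widetilde Z_i$ and $T=\widetilde T_i$. In both cases $T$ is smooth, and each bijection $\widetilde T_i\to T$ is then an isomorphism.

Choose a function $t$ on $(U,p)$ that restricts to a coordinate on $T$. It is part of a coordinate system $(t,u_i)$ on $\widetilde Z_i$ in which $\widetilde T_i=\{u_i=0\}$. So $(\Sigma,T)$ is topologically a product over the $t$-disc. It follows that $t$ has no vanishing cycles on any complex supported on $\Sigma$ whose cohomology is locally constant on $T$ and on $\Sigma\setminus T$.

Applying this to $P$ and using (C), we get $dt(p)\notin\Lambda(g)$. By (B), $(\phi_t\mathcal F)_p=0$.

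Let $\mathcal F'$ be the extension by zero of $\mathcal F|_{U\setminus T}$. We claim that $(\phi_t\mathcal F')_p=0$ as well. It suffices to check this for the cohomology sheaves of $\mathcal F$, restricted to $\Sigma\setminus T$ or to $U\setminus\Sigma$ and extended by zero. On $\Sigma\setminus T\subset T_2$ they are locally constant, so the product structure applies. On $U\setminus\Sigma$ they are constant near $p$, because $\Sigma$ has complex codimension at least two. This suffices, since $t$ has no vanishing cycles on a constant sheaf on $U$ or on $\Sigma$.

It follows that $\phi_t(\mathcal F|_T)_p=0$. Since $t$ is a coordinate on $T$, this says that the cohomology of $\mathcal F|_T$ is locally constant at $p$. ∎

## 3. The top Lê number in a family

Setup: Let $F:(\mathbf C^n\times\mathbf C,0)\to(\mathbf C,0)$ be holomorphic, and put $f_t=F(\cdot,t)$. Assume $f_t(0)=0$ and $f_0\not\equiv0$. The family is *topologically trivial* if there is a germ of homeomorphism $\Phi(x,t)=(h_t(x),t)$, with $h_t(0)=0$, that carries $V(f_0)\times\mathbf C$ onto $V(F)$. It is *right trivial* if moreover $f_t\circ h_t=f_0$.

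We call $\Phi$ *stratified* if there is a Whitney stratification of $V(f_0)$ which each $h_t$ carries to a Whitney stratification of $V(f_t)$. No Whitney condition is imposed along the parameter axis.

**Lemma (3.1)** *Suppose that $F$ is square-free and the family is topologically trivial. Then, near the origin:*

1. *$|\partial F/\partial t|\le C|d_xF|$;*
2. *each $f_c$ is square-free, and $S(f_c)=h_c(S(f_0))$;*
3. *$\operatorname{mult}_0f_0=\operatorname{mult}_0F$;*
4. *for small $c\ne0$, the restriction to $\{t=c\}$ of an $F$-admissible complex is $f_c$-admissible.*

**Proof.** In the coordinates given by $\Phi$, the complex $\phi_{F^2}\mathbf C$ is pulled back from the first factor. So $t$ has no vanishing cycles on it, and (C) gives $dt(0)\notin\Lambda(F^2)$. Since $0\in V(F)=S(F^2)$, this says that $[dt]$ is not a limit of directions $[dF]$ at $0$. This is (1).

By (1), $S(f_c)=S(F)\cap\{t=c\}$. By A'Campo's theorem this is the image under $h_c$ of the singular set of the reduced hypersurface $V(f_0)$. It therefore has codimension at least two, which gives (2).

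By rescaling, (1) also holds for the initial form of $F$. If that form were $t^kG$ with $k\ge1$ and $G(x,0)\not\equiv0$, the inequality would fail as $t\to0$ for general $x$. This gives (3).

By (1), the slice $\{t=c\}$ is non-characteristic for an $F$-admissible complex. By [KS, 5.4.13], it suffices for (4) to show that the covectors of $\Lambda(F)$ over the slice restrict to covectors of $\Lambda(f_c)$.

Let $N$ be the closure of the graph of $[d_xF]$, and let $N_0$ be its part over $S(F)$. The non-zero covectors of $\Lambda(F)$ restrict to directions in $N_0$. Now $N$ is irreducible of dimension $n+1$, and $\dim N_0\le n$. For small $c\ne0$, no component of $N_0$ lies in $\{t=c\}$. So no component of $N\cap\{t=c\}$ lies in $N_0$, and $N\cap\{t=c\}$ is the closure of the graph of $[df_c]$. This proves (4). ∎

**Theorem (3.2)** *Let $f_t$ be a topologically trivial family. Assume one of the following:*

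- *(a) the singular set of the reduced hypersurface $V(f_0)$ has dimension at most two, as is always the case if $n\le4$;*
- *(b) the trivialization is stratified.*

*Then $\operatorname{mult}_0f_t$, the multiplicity of the reduced hypersurface $V(f_t)$, and the Lê number $\lambda^{n-1}(f_t)$ are independent of $t$ for small $t$. In particular, the top Lê number of $f_t^2$ is constant.*

**Proof.** Suppose first that $F$ is square-free. Let $m$ be the multiplicity of $F$ at $(0,c)$ for small $c\ne0$. By semicontinuity and Lemma 3.1(3),
$$m\le\operatorname{mult}_0f_c\le\operatorname{mult}_0f_0=\operatorname{mult}_0F .$$
It suffices to exclude $\operatorname{mult}_0F>m$. Take $\varepsilon:\mathcal F\to\mathbf k$ from Theorem 1.1, applied to $F$ and $m$. We will show that $\varepsilon_0\neq0$.

Fix a Whitney stratification $\mathcal S$ of $V(f_0)$; in case (b) take the given one. For small $c\neq0$, the complex $\mathcal F_c=\mathcal F|_{t=c}$ is $f_c$-admissible by Lemma 3.1(4). We claim that $h_c^*\mathcal F_c$ is $\mathcal S$-constructible.

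In case (b) this holds because $h_c(\mathcal S)$ is a Whitney stratification of $V(f_c)$. In case (a), Lemma 2.3 applies to $f_c$ by Lemma 3.1(2). The homeomorphism $h_c$ carries the sets $\Sigma,T_2,T_1,\Sigma_0$ of $f_0$ to those of $f_c$. The former are unions of strata of $\mathcal S$, and $\Sigma_0$ is discrete. The claim follows.

Choose a small ball $B_\rho$ on which $\mathcal S$ is conical with vertex $0$. This choice does not depend on $c$. By the claim, the map
$$H^0(h_c(B_\rho),\mathcal F_c)\to H^0(\mathcal F)_{(0,c)}$$
is an isomorphism. Since $\varepsilon_{(0,c)}\ne0$, there is a class $\sigma\in H^0(h_c(B_\rho),\mathcal F_c)$ whose image under $\varepsilon$ is a non-zero constant.

Since $\Phi$ is a homeomorphism, there is $\rho'>0$ with $B_{\rho'}\subset h_c(B_\rho)$ for all small $c$. Take $\rho'$, and then $c$, small enough for (B). By Lemma 3.1(1) we have $dt(0)\notin SS(\mathcal F)$. So the natural map
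$$H^0(\mathcal F)_0\to H^0(B_{\rho'}\times\{c\},\mathcal F)$$
is an isomorphism, and it commutes with $\varepsilon$. The restriction of $\sigma$ therefore comes from a germ at $0$ with non-zero image under $\varepsilon_0$. By Theorem 1.1, $\operatorname{mult}_0F\le m$.

In general, write $F=\prod G_i^{k_i}$ with the $G_i$ distinct and irreducible, and let $m_i(t)=\operatorname{mult}_0G_i(\cdot,t)$. The square-free case, applied to $\prod G_i$, shows that $\sum m_i(t)$ is constant. Each $m_i$ is upper semicontinuous, so each is constant.

By Lemma 3.1(2), $\prod G_i(\cdot,t)$ is square-free. Hence the three numbers in the statement are $\sum k_im_i$, $\sum m_i$ and $\sum(k_i-1)m_i$. The last assertion follows by replacing $F$ with $F^2$. ∎

The case that we leave open is the following.

**Question 3.3.** Does Theorem 3.2 hold with neither (a) nor (b)?

The proof shows that it would suffice to extend Lemma 2.3 to singular sets of every dimension. Our argument for that lemma depends on Mumford's theorem, which fails in dimension three.

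## 4. Examples

The first example recovers the theorem of [BP] for holomorphic families.

**Example (4.1)** Let $f_t$ be a family of isolated singularities with constant Milnor number. Then $S(F)$ is the $t$-axis, and by Lê and Saito [LS] the ratio $|\partial F/\partial t|/|d_xF|$ tends to $0$ along it. So $\Lambda(F)$ lies in the conormal bundle of the axis.

By (A), the sheaf $H^0(\mathcal F)$ of Theorem 1.1 is locally constant on the axis. Hence $\varepsilon_x$ vanishes either at all points of the axis near $0$ or at none, and $F$ is equimultiple along the axis. Part (3) of Lemma 3.1 uses only part (1), so $\operatorname{mult}_0f_t$ is constant.

The next two examples show that Theorem 3.2 has no analogue for the other Lê numbers. Write $s$ for the dimension of the critical set. We use two operations, both of which preserve right triviality. Adding the square of a new variable changes neither $s$ nor the Lê numbers. Adding a variable on which the function does not depend raises by one both $s$ and the index of each Lê number.

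For $r\ge3$, let $b_t$ be the Briançon–Speder family $x^5+txy^6+y^7z+z^{15}$, plus the squares of $r-3$ new variables. It is right trivial by [DG]. In its $\mu^*$-sequence, $\mu^{(r)}$ and $\mu^{(r-2)}$ are constant and $\mu^{(r-1)}$ jumps [BS].

**Example (4.2)** Let $1\le s\le n-2$. The family
$$(x^{15}+y^{10}+z^6)^2-(xy+tz)^{12}$$
is right trivial, has a one-dimensional critical set, and has non-constant $\lambda^1$ ([BG, Lemma 1.6]). Since $\lambda^0-\lambda^1$ is the reduced Euler characteristic of the Milnor fiber, $\lambda^0$ also jumps. The two operations then give jumps of $\lambda^s$ and $\lambda^{s-1}$ on $\mathbf C^n$.

For $i\le s-2$, take $r=s-i+1$ and consider $wb_t$, where $w$ is a new variable. Its critical set has dimension $r-1$. Its $\lambda^0$ counts the critical points of a small generic linear perturbation. These correspond to the critical points of a generic linear form on the Milnor fiber of $b_t$. So $\lambda^0=\mu^{(r)}+\mu^{(r-1)}$, which jumps. The two operations give a jump of $\lambda^i$ on $\mathbf C^n$.

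**Example (4.3)** Let $s=n-1$ and $n\geq3$. By [BG, Lemma 1.2],
$$\lambda^0(b_t^2)=2\mu^{(r)}+\mu^{(r-1)},\qquad\lambda^1(b_t^2)=\mu^{(r-1)}+\mu^{(r-2)}.$$
Both numbers jump. Taking $3\le r\le n$ and adding $n-r$ variables gives a jump of $\lambda^i$ for each $i\le n-2$.

Together with Theorem 3.2 and the topological invariance of the Milnor number, these examples answer the family version of [BG, Question 1.7] in three and four variables, in terms of the dimension of the critical set.

**Corollary (4.4)** *Let $n=3$ or $4$, and let $0\le i\le s\le n-1$. The Lê number $\lambda^i$ is constant in every right trivial family on $\mathbf C^n$ with $s$-dimensional critical set if and only if $s=0$ or $i=s=n-1$. The "only if" part holds for every $n\ge3$.*
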